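\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\DeclareMathOperator{\CR}{CR}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hZ}{\hat Z}

\begin{document}

\title[Chain classes of expansive homeomorphisms]{On the chain classes of expansive homeomorphisms of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which dynamical systems occur as chain classes of expansive homeomorphisms of closed manifolds. We show that every expansive homeomorphism of a compact metric space is conjugate to an isolated subsystem of an expansive homeomorphism of a closed manifold, and that this subsystem is a chain class whenever it is chain transitive. Every subshift occurs in this way for an expansive $C^\infty$ diffeomorphism of the $3$-manifold $\T^3\#\T^3$. Consequently, expansive diffeomorphisms of closed $3$-manifolds need not be finitely presented, and their entropy takes every sufficiently large real value. Both conclusions fail in dimension two.
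\end{abstract}

\maketitle

\section{Introduction and main results}

A homeomorphism $f$ of a compact metric space is \emph{expansive} if there is $\delta>0$ such that $d(f^nx,f^nx')\le\delta$ for all $n\in\Z$ implies $x=x'$. On totally disconnected spaces these are the subshifts, whose recurrent behavior is very diverse. On manifolds, expansiveness is known to have strong consequences. Hiraide \cite{Hi} and Lewowicz \cite{Le} proved that an expansive homeomorphism of a closed surface is conjugate to an Anosov or pseudo-Anosov map. Vieitez \cite{Vi} proved that an expansive $C^{1+\theta}$ diffeomorphism of a closed orientable $3$-manifold with no wandering points is conjugate to a toral automorphism. Artigue, Brum and Potrie \cite{ABP} obtained a local product structure on an open dense set in every dimension, provided that topologically hyperbolic periodic points are dense.

Wandering points do occur from dimension three on. Franks and Robinson \cite{FR} constructed an expansive diffeomorphism of $\T^3\#\T^3$ whose nonwandering set consists of an attractor and a repeller. It is \emph{quasi-Anosov}, that is, every nonzero tangent vector has an unbounded orbit. Ma\~n\'e \cite{M1,M2} showed that quasi-Anosov diffeomorphisms form the $C^1$ interior of the set of expansive diffeomorphisms and that they satisfy Axiom~A. Thus their recurrent dynamics is still of a classical kind.

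A common framework for such dynamics was given by Fried \cite{Fr}. A system is \emph{finitely presented} if it is an expansive factor of a shift of finite type. Hyperbolic basic sets and pseudo-Anosov maps are finitely presented. Finitely presented systems have Markov partitions and rational zeta functions, and there are only countably many of them up to conjugacy. The description of expansive homeomorphisms in dimension at least three is a long-standing problem (see \cite{LC} for a survey of the subject). We consider the following part of it.

\begin{que}\label{que:main}
Is an expansive homeomorphism of a closed manifold, in particular of a closed $3$-manifold, finitely presented on its chain recurrent set? Which systems can be its chain classes?
\end{que}

We know of no answer in the literature, and we answer both parts. Throughout the paper $M=\T^3\#\T^3$, the map $g\colon M\to M$ is a fixed power of the Franks--Robinson diffeomorphism, and $\Omega_0$ is its nonwandering set.

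\begin{thm}\label{thm:general}
Let $\varphi$ be an expansive homeomorphism of a nonempty compact metric space $Z$, and put $j=4\dim Z+3$. There are an expansive homeomorphism $f$ of the closed manifold $M^j$ and an isolated invariant set $\hZ\subset M^j\setminus\Omega_0^j$ such that:
\begin{enumerate}
\item $f|_{\hZ}$ is conjugate to $\varphi$,
\item $f$ is isotopic to $G=g\times\dots\times g$ and equals $G$ near $\Omega_0^j$,
\item the chain classes of $f$ are exactly those of $G$ and those of $f|_{\hZ}$.
\end{enumerate}
\end{thm}

Here $\dim Z$ is finite by a theorem of Ma\~n\'e \cite{M3}. A chain class of an expansive homeomorphism is itself expansive and chain transitive, so we obtain a complete characterization.

\begin{cor}
A homeomorphism of a compact metric space is conjugate to a chain class of an expansive homeomorphism of a closed manifold if and only if it is expansive and chain transitive.
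\end{cor}

For subshifts the construction can be made smooth and three-dimensional.

\begin{thm}\label{thm:three}
If $(Z,\varphi)$ is a subshift, then the conclusions of Theorem~\ref{thm:general} hold with $j=1$ and with $f$ a $C^\infty$ diffeomorphism of $\T^3\#\T^3$.
\end{thm}

It is classical that every subshift embeds in an Anosov diffeomorphism, but there it lies inside a finitely presented chain class. The point of Theorem~\ref{thm:three} is that no further recurrence is created near $\hZ$, while the map is expansive on the whole manifold. In Section~\ref{sec:cons} we deduce that an expansive $C^\infty$ diffeomorphism of $\T^3\#\T^3$
\begin{enumerate}
\item need not be finitely presented, either on $M$ or on its chain recurrent set,
\item can have infinitely many chain classes, or a zeta function that is not rational,
\item can have any sufficiently large entropy, and any metrizable Choquet simplex as its set of measures of maximal entropy.
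\end{enumerate}
By \cite{Hi,Le}, three is the least dimension in which any of this can happen.

We obtain $f$ by delaying the orbits of $G$ inside a wandering tube until a copy of $Z$ stops advancing. Trapping a prescribed set in this manner is the idea behind the plugs of Wilson \cite{Wi} and Schweitzer \cite{Sc}. On surfaces, the wandering region between an attractor and a repeller was used in \cite{APV} to produce examples with weaker forms of expansiveness. Our task is to retain full expansiveness. In Section~\ref{sec:tube} we find an invariant curve transverse to the sum of the stable and unstable directions of $g$. In Section~\ref{sec:insert} we show that even an unbounded delay along this curve cannot turn a pair of points on an unstable leaf into a pair on a stable leaf. The two theorems are proved in Section~\ref{sec:models}.

\section{Preliminaries}

Let $f$ be a homeomorphism of a compact metric space. A compact set $K$ with $f(K)=K$ is \emph{isolated} if it has a neighborhood in which every full orbit lies in $K$. An \emph{$\eps$-chain} is a sequence $x_0,\dots,x_n$, $n\ge1$, with $d(fx_i,x_{i+1})<\eps$ for $i<n$. The \emph{chain recurrent set} $\CR(f)$ consists of the points joined to themselves by $\eps$-chains for all $\eps>0$. Two such points lie in the same \emph{chain class} if they are joined in both directions by $\eps$-chains for all $\eps>0$. The system is \emph{chain transitive} if the whole space is one class. We use two standard facts \cite{Co,Ro}.
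\begin{itemize}
\item The restriction of $f$ to a chain class is chain transitive.
\item If $B$ is closed and $f(B)\subset\operatorname{Int}B$, then no point of $f^{-1}(B)\setminus B$ is chain recurrent.
\end{itemize}

Points $x,x'$ are \emph{forward $\delta$-close} if $d(f^nx,f^nx')\le\delta$ for all $n\geq0$, and \emph{backward $\delta$-close} if this holds for all $n\le0$. Subshifts are two-sided and have finite alphabets. Products carry the maximum metric and Euclidean spaces the maximum norm.

We recall what we need about the example of Franks and Robinson. It is obtained by gluing a derived-from-Anosov (DA) map of $\T^3$ to the inverse of such a map, after removing the source of the first and the sink of the second.

\begin{thm}[\cite{FR}; expansiveness follows from \cite{M1}]\label{thm:FR}
There is an expansive $C^\infty$ Axiom~A diffeomorphism $g$ of $M=\T^3\#\T^3$ with the following properties.
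\begin{enumerate}
\item The nonwandering set is $\Omega_0=A\cup R$, where $A$ is a DA attractor with one-dimensional stable manifolds and $R$ is a DA repeller with one-dimensional unstable manifolds.
\item Every point $x$ of $W=M\setminus\Omega_0$ lies on a stable manifold of $A$ and on an unstable manifold of $R$, and their tangent lines $E^s(x)$ and $E^u(x)$ are distinct.
\end{enumerate}
\end{thm}

These properties pass to positive powers of $g$. The DA construction creates a saddle $p\in A$ with a stable separatrix that comes from the removed source and is disjoint from $A$. Passing to a power if necessary, we therefore have a fixed point $p\in A$ and a $g$-invariant component $\ell$ of $W^s(p)\setminus\{p\}$ contained in $W$.

Since $(A,R)$ is an attractor--repeller pair, $g$ acts freely, properly and cocompactly on $W$. Hence $O=W/g$ is a closed $3$-manifold. The continuous line fields $E^s,E^u$ descend to $O$, and $\ell$ projects to a closed curve $\ell_0$ tangent to $E^s$. Replacing $g$ by $g^2$ replaces $\ell_0$ by its double cover. So we may assume that the line bundles $E^s$, $E^u$ and $TO/(E^s\oplus E^u)$ are trivial near $\ell_0$. This fixes $g$ for the rest of the paper.

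The line field $E^s$ is uniquely integrable. Indeed, the length of a compact $C^1$ curve tangent to $E^s$ tends to zero under iteration, so the curve lies in one stable manifold. We also need the following form of the stable manifold theorem.

\begin{lem}\label{lem:leaf}
For every compact $K\subset W$ and every $\eps>0$ there is $\delta>0$ with the following property. If $x\in K$ and $x'\in M$ are forward (respectively backward) $\delta$-close for $g$, then they are joined by a path of length less than $\eps$ tangent to $E^s$ (respectively $E^u$).
\end{lem}

\begin{proof}
Fix a small $r>0$. For $a\in A$, the set $W^s_{2r}(a)$ of points forward $2r$-close to $a$ is a $C^1$ arc, on which arc length is at most twice the distance in $M$. The sets $W^s_r(a)$, $a\in A$, cover a neighborhood of $A$ (see \cite{Ro}). Choose $N$ such that $g^N(K)$ lies in this neighborhood. If $\delta\le r$, then $g^Nx$ and $g^Nx'$ lie on one arc $W^s_{2r}(a)$ and are joined in it by a path of length at most $2\delta$. Its image under $g^{-N}$ is shorter than $\eps$ when $\delta$ is small. The backward case is symmetric.
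\end{proof}

\section{A transverse tube}\label{sec:tube}

\begin{lem}\label{lem:loop}
Every neighborhood of $\ell_0$ in $O$ contains a smooth embedded closed curve which is homotopic to $\ell_0$ and everywhere transverse to $E^s\oplus E^u$.
\end{lem}

\begin{proof}
We work in a small tubular neighborhood of $\ell_0$. Let $X$ be a continuous unit vector field spanning $E^s$ whose lift along $\ell$ points towards $p$. Let $\omega$ be a continuous $1$-form with kernel $E^s\oplus E^u$. Take a small smooth disc $\Sigma$ transverse to $X$ and centered at a point $v_0\in\ell_0$. Since $X\in\ker\omega$, the form $\omega$ is nonzero on $T\Sigma$. We can therefore identify $\Sigma$ with a round disc in $\R^2$ so that $\omega(e_2)>0$ on $\Sigma$, where $e_2$ is the second coordinate vector.

Let $\theta$ be the first return map of $X$ to $\Sigma$, defined near $v_0$. Lift $\Sigma$ to a disc in $W$ close to $p$, and let $\pi$ be the projection onto $W^u_{\mathrm{loc}}(p)$ along local stable manifolds. It maps $\Sigma$ homeomorphically onto a neighborhood of $p$ in $W^u_{\mathrm{loc}}(p)$. The points $v$ and $g(\theta(v))$ lie on one local stable manifold, so $\pi\circ\theta=g^{-1}\circ\pi$. Thus $v_0$ is an attracting fixed point of $\theta$ and has index $1$. On every small circle around $v_0$, the nonzero vector $v-\theta(v)$ then takes every direction. Fix $v$ close to $v_0$ for which it is a positive multiple of $e_2$.

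Choose smooth vector fields $X_i$ converging uniformly to $X$ with $\omega(X_i)>0$. By the Arzel\`a--Ascoli theorem and unique integrability, the $X_i$-orbits of $v$ converge to its $X$-orbit, uniformly on bounded time intervals. After one turn they meet $\Sigma$ at points $v_i$ converging to $\theta(v)$. For large $i$, the form $\omega$ is positive along the straight segment in $\Sigma$ from $v_i$ to $v$. This segment and the $X_i$-orbit from $v$ to $v_i$ form a piecewise smooth loop, homotopic to $\ell_0$, along which $\omega$ is positive. Positivity of $\omega$ is an open convex condition on tangent vectors. So we can round the two corners, and then make the loop embedded by a $C^1$-small perturbation.
\end{proof}

\begin{lem}\label{lem:tube}
For every $\eta>0$ there is a $g$-invariant open set $U\subset W$ with smooth coordinates $(w^s,w^u,t)\in D\times\R$, where $D\subset\R^2$ is an open disc centered at $0$, such that the following hold.
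\begin{enumerate}
\item $g(w^s,w^u,t)=(w^s,w^u,t+1)$.
\item The function $t$ extends to a continuous function $L\colon M\to[-\infty,\infty]$ which equals $\infty$ on $A$, equals $-\infty$ on $R$, is finite on $W$, and satisfies $L\circ g=L+1$.
\item For every compact $K\subset U$ there is $\delta>0$ such that, if $x\in K$ and $x'$ are backward $\delta$-close, then $x'\in U$ and the differences of their coordinates satisfy
$$\max\{|\Delta w^s|,|\Delta t|\}\le\eta|\Delta w^u|.$$
For forward $\delta$-close points the same holds with $s$ and $u$ exchanged.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma\colon\R/\Z\to O$ be the curve from Lemma~\ref{lem:loop}, oriented so that its lift satisfies $\tilde\gamma(t+1)=g(\tilde\gamma(t))$. Along $\gamma$ choose continuous unit fields $X^s,X^u$ spanning $E^s,E^u$, and smooth fields $Y^s,Y^u$ close to them. As $X^s,X^u,\gamma'$ is a frame, the map
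$$(w^s,w^u,t)\mapsto\exp_{\gamma(t)}(w^sY^s+w^uY^u)$$
embeds $\overline D\times\R/\Z$ in $O$ for a small disc $D$. Let $U\subset W$ be the preimage of the open solid torus, with the lifted coordinates. This gives (1).

If the approximations are good and $D$ is small, then on $U$ every vector in $E^u$ has $w^s$- and $t$-components at most $\eta$ times its $w^u$-component in absolute value. The symmetric statement holds for $E^s$. Integrating along the paths given by Lemma~\ref{lem:leaf}, we get (3).

The infinite cyclic covering $W\to O$ is induced by a map $O\to\R/\Z$. Its lift is a continuous function $L_0\colon W\to\R$ with $L_0\circ g=L_0+1$. The difference $t-L_0$ descends to the closed solid torus. Extend it continuously to $O$, lift the extension to $W$, and add it to $L_0$ to obtain $L$. Since $O$ is compact, $L$ tends to $\infty$ at $A$ and to $-\infty$ at $R$. This proves (2).
\end{proof}

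\section{Inserting an expansive set}\label{sec:insert}

Fix $j\ge1$. Put $E=\R^{j-1}\times\R^j\times\R^j$ and write its points as $z=(z^c,z^s,z^u)$. For $j=1$ the first factor is trivial.

\begin{defn}\label{df:model}
A \emph{model} in $E$ consists of an isotopy $(k_r)_{r\in\R}$ of homeomorphisms of $E$ and a compact set $\Lambda\subset E$ such that, writing $H=k_1$:
\begin{enumerate}
\item[(a)] $k_0$ is the identity and $k_{r+1}=k_r\circ H$ for all $r$,
\item[(b)] $H(\Lambda)=\Lambda$ and $H|_\Lambda$ is expansive.
\end{enumerate}
We also require a bounded open neighborhood $V$ of $\Lambda$ and constants $C,\lambda>1$, $\rho>0$ such that for all $z,\bar z\in V$ with $|z-\bar z|<\rho$, all $r,\bar r\in[-6,6]$ and $\sigma\in\{s,u\}$:
\begin{enumerate}
\item[(c)] $|(Hz)^s-(H\bar z)^s|=\lambda^{-1}|z^s-\bar z^s|$ and $|(Hz)^u-(H\bar z)^u|=\lambda|z^u-\bar z^u|$,
\item[(d)] $C^{-1}|z^\sigma-\bar z^\sigma|\le|(k_rz)^\sigma-(k_r\bar z)^\sigma|\le C|z^\sigma-\bar z^\sigma|$,
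\item[(e)] $|(k_rz)^\sigma-(k_{\bar r}z)^\sigma|\le C|r-\bar r|$.
\end{enumerate}
The model is \emph{smooth} if $(k_r)$ is a $C^\infty$ isotopy of diffeomorphisms.
\end{defn}

No regularity beyond continuity is required of the component $(k_rz)^c$.

Fix a model. Choose $\eta>0$ with
\begin{equation}\label{eq:eta}
C^2(1+C)\eta<1-C\eta,
\end{equation}
and take $U$ and $L$ from Lemma~\ref{lem:tube}. The map $G=g\times\dots\times g$ is an expansive diffeomorphism of $M^j$ which preserves $U^j$. Let $(w^s_i,w^u_i,t_i)$ be the coordinates on the $i$-th factor of $U^j$, and put
$$t=t_1,\quad w^c=(t_2-t_1,\dots,t_j-t_1),\quad w^s=(w_i^s)_{i\le j},\quad w^u=(w_i^u)_{i\le j}.$$
In the coordinates $(w^c,w^s,w^u,t)$, the map $G$ adds $1$ to $t$ and changes nothing else. Choose $\eps\in(0,1)$ so small that
$$\chi(z,t)=\bigl((k_{-t}z)^c,\ \eps(k_{-t}z)^s,\ \eps(k_{-t}z)^u,\ t\bigr)$$
belongs to $U^j$ for all $(z,t)\in\overline V\times[-6,6]$. The formula defines a homeomorphism of $E\times\R$. Hence $\chi$ embeds $\overline V\times[-6,6]$ in $U^j$, and the image of $V\times(-6,6)$ is open. By (a),
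\begin{equation}\label{eq:G}
G(\chi(z,t))=\chi(Hz,t+1)\qquad\text{if }z,Hz\in V\text{ and }-6<t<5.
\end{equation}

\begin{lem}\label{lem:cones}
There is $\delta_0>0$ such that for any two distinct points $x=\chi(z,t)$ and $\bar x=\chi(\bar z,\bar t)$ of $\chi(V\times(-6,6))$:
\begin{enumerate}
\item if they are backward $\delta_0$-close for $G$, then $|z^s-\bar z^s|<|z^u-\bar z^u|$,
\item if they are forward $\delta_0$-close for $G$, then $|z^u-\bar z^u|<|z^s-\bar z^s|$.
\end{enumerate}
\end{lem}

\begin{proof}
By symmetry it is enough to prove (1). For small $\delta_0$ we have $|z-\bar z|<\rho$, and Lemma~\ref{lem:tube}(3) applies in each of the $j$ factors. Put $a=|\Delta w^u|/\eps$. The points differ in some factor, so $a>0$. Moreover $|\Delta w^s|/\eps\le\eta a$ and $|t-\bar t|\le\eta a$. For $\sigma\in\{s,u\}$,
$$\Delta w^\sigma/\eps=\bigl((k_{-t}z)^\sigma-(k_{-t}\bar z)^\sigma\bigr)+\bigl((k_{-t}\bar z)^\sigma-(k_{-\bar t}\bar z)^\sigma\bigr).$$
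By (e), the second summand has norm at most $C\eta a$. Now (d) and \eqref{eq:eta} give
$$|z^s-\bar z^s|\le C(1+C)\eta a<C^{-1}(1-C\eta)a\le|z^u-\bar z^u|.\qedhere$$
\end{proof}

We now define the delay. The set
$$V_0=\{z\in E: H^iz\in V\text{ for }|i|\le8\}$$
is an open neighborhood of $\Lambda$. Let $Z\subset\Lambda$ be closed with $H(Z)=Z$. Choose $C^\infty$ functions $b\colon E\to[0,1]$ and $c\colon\R\to[0,1]$ such that
\begin{gather*}
b^{-1}(1)=Z,\qquad\supp b\subset V_0,\\
c^{-1}(1)=\{0\},\qquad\supp c\subset[-2,2],\qquad|c'|<1.
\end{gather*}
For each $z$, the map $t\mapsto t-b(z)c(t)$ is an increasing diffeomorphism of $\R$ which is the identity outside $[-2,2]$. Therefore
$$P(\chi(z,t))=\chi\bigl(z,t-b(z)c(t)\bigr)$$
defines a homeomorphism $P$ of $M^j$, equal to the identity outside the compact set $S=\chi(\supp b\times[-2,2])$. Put
$$f=G\circ P,\qquad\hZ=\chi(Z\times\{0\}).$$
The set $U^j$ is $f$-invariant, $f=G$ outside $S$, and by \eqref{eq:G},
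\begin{equation}\label{eq:f}
f(\chi(z,t))=\chi\bigl(Hz,\,t+1-b(z)c(t)\bigr)\qquad\text{if }z,Hz\in V\text{ and }|t|<5.
\end{equation}
In particular, $f(\hZ)=\hZ$ and $f|_{\hZ}$ is conjugate to $H|_Z$. For $x\in U^j$ the increment $t(fx)-t(x)$ lies in $[0,1]$. It equals $1$ outside $S$, and it vanishes exactly on $\hZ$.

\begin{lem}\label{lem:bounded}
A full $f$-orbit in $U^j$ along which $t$ is bounded lies in $\hZ$. In particular, $\hZ$ is isolated.
\end{lem}

\begin{proof}
Let $\tau_n=t(f^nx)$. This sequence is nondecreasing and bounded, so its increments tend to $0$ as $n\to\pm\infty$. This forces $c(\tau_n)\to1$, and hence $\tau_n\to0$, in both directions. By monotonicity $\tau_n=0$ for all $n$. All increments vanish, so the orbit lies in $\hZ$.
\end{proof}

The next lemma says that an orbit which is delayed at all makes its whole passage inside the chart. Put $K=\bigcup_{|i|\le7}H^i(\supp b)$. This set is compact and $K\cup H(K)\subset V$.

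\begin{lem}\label{lem:passage}
Suppose that the orbit $x_n=f^nx$ meets $S$, and let $\tau_n=t(x_n)$. Then $I=\{n\in\Z:|\tau_n|\le4\}$ is a nonempty interval of integers, and $x_n=\chi(z_n,\tau_n)$ with $z_n\in K$ for every $n\in I$.
\end{lem}

\begin{proof}
The first assertion follows from monotonicity of $(\tau_n)$. Let $n\in I$, and let $m$ be an integer nearest to $n$ with $x_m\in S$. Write $x_m=\chi(z,\tau_m)$, where $z\in\supp b$ and $|\tau_m|\le2$. For $i$ strictly between $m$ and $n$ we have $x_i\notin S$, so $\tau_{i+1}-\tau_i=1$. As $|\tau_n-\tau_m|\le6$, we get $|n-m|\le7$. Thus $H^{i-m}z\in K$ and $|\tau_i|\le4$ for all $i$ between $m$ and $n$. The map $P$ preserves the coordinate $z$. Applying \eqref{eq:G} step by step, forwards or backwards, we obtain $x_n=\chi(H^{n-m}z,\tau_n)$.
\end{proof}

\begin{thm}\label{thm:insert}
The homeomorphism $f$ is expansive. It is isotopic to $G$ and equals $G$ near $\Omega_0^j$. Its chain classes are those of $G$ and those of $f|_{\hZ}$. If the model is smooth, then $f$ is a $C^\infty$ diffeomorphism.
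\end{thm}

\begin{proof}
An isotopy is obtained by replacing $b$ with $rb$, $0\le r\le1$. The compact set $S$ is disjoint from $\Omega_0^j$, so $f=G$ near $\Omega_0^j$. For a smooth model, $\chi$ and $P$ are $C^\infty$ diffeomorphisms, and hence so is $f$.

\smallskip
\emph{Expansiveness.} Take $\delta\in(0,\delta_0]$ which is an expansivity constant for both $G$ and $f|_{\hZ}$. By compactness we may also require the following. Every point within distance $\delta$ of a point $\chi(z,t)$, with $z\in K$ and $|t|\le4$, has the form $\chi(\bar z,\bar t)$ with
\begin{equation}\label{eq:near}
\bar z,H\bar z\in V,\qquad|z-\bar z|<\rho,\qquad|t-\bar t|<1.
\end{equation}
Suppose that $x\ne\bar x$, and that $x_n=f^nx$ and $\bar x_n=f^n\bar x$ satisfy $d(x_n,\bar x_n)\le\delta$ for all $n\in\Z$. If neither orbit meets $S$, then both are $G$-orbits, contrary to the choice of $\delta$. So we may assume that $(x_n)$ meets $S$.

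Let $I$, $z_n$ and $\tau_n$ be as in Lemma~\ref{lem:passage}. For $n\in I$, write $\bar x_n=\chi(\bar z_n,\bar\tau_n)$ as in \eqref{eq:near}, and put
$$s_n=|z_n^s-\bar z_n^s|,\qquad u_n=|z_n^u-\bar z_n^u|.$$
Both numbers are less than $\rho$. By \eqref{eq:f} and condition (c),
\begin{equation}\label{eq:growth}
s_{n+1}=\lambda^{-1}s_n,\qquad u_{n+1}=\lambda u_n\qquad\text{whenever }n,n+1\in I.
\end{equation}

Suppose that $I$ has a least element $n_0$. Then $\tau_{n_0-1}<-4$, so $\tau_{n_0}<-3$ and $\bar\tau_{n_0}<-2$. The backward $f$-orbits of $x_{n_0}$ and $\bar x_{n_0}$ avoid $S$, so they are backward $G$-orbits. Lemma~\ref{lem:cones} gives
\begin{equation}\label{eq:in}
s_{n_0}<u_{n_0}.
\end{equation}
In particular $u_{n_0}>0$. By \eqref{eq:growth} and $u_n<\rho$, the interval $I$ is then bounded above.

Suppose that $I$ has a greatest element $n_1$. Then $\tau_{n_1}>3$ and $\bar\tau_{n_1}>2$, so the forward $f$-orbits of $x_{n_1}$ and $\bar x_{n_1}$ are forward $G$-orbits. Lemma~\ref{lem:cones} gives
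\begin{equation}\label{eq:out}
u_{n_1}<s_{n_1},
\end{equation}
and by \eqref{eq:growth} and $s_n<\rho$, the interval $I$ is bounded below.

Hence $I$ is either finite or equal to $\Z$. If it is finite, then \eqref{eq:growth}--\eqref{eq:out} yield the contradiction
$$s_{n_1}\le s_{n_0}<u_{n_0}\le u_{n_1}<s_{n_1}.$$
If $I=\Z$, then $t$ is bounded along both orbits. By Lemma~\ref{lem:bounded} both lie in $\hZ$, again contrary to the choice of $\delta$. Thus $f$ is expansive.

\smallskip
\emph{Chain classes.} Let $L_1\colon M^j\to[-\infty,\infty]$ be $L$ applied to the first coordinate. It extends the function $t$ on $U^j$. Put $F=\Omega_0\times M^{j-1}$. Then $L_1(fx)>L_1(x)$ for $x\notin F\cup\hZ$, while $L_1$ is infinite on $F$ and zero on $\hZ$. So for each real $a\neq0$, the closed set $\{L_1\ge a\}$ is mapped by $f$ into $\{L_1>a\}$. Given $x\notin F\cup\hZ$, we may take $a\ne0$ strictly between $L_1(x)$ and $L_1(fx)$, and we conclude that $x\notin\CR(f)$.

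The sets $F$ and $\hZ$ are compact, invariant and disjoint. Since every chain class is chain transitive, the classes of $f$ are those of $f|_F$ and those of $f|_{\hZ}$. Finally, $f|_F=G|_F$ and $\CR(G)=\Omega_0^j\subset F$, so the classes of $f|_F$ are those of $G$.
\end{proof}

\section{Models for expansive systems}\label{sec:models}

It remains to place the given system in a model. For subshifts we use a planar horseshoe whose strips can be moved into position without being rotated.

\begin{lem}\label{lem:baker}
For every $m\ge2$ there is a smooth model with $j=1$ such that $H|_\Lambda$ is conjugate to the full shift on $m$ symbols.
\end{lem}

\begin{proof}
Put $\lambda=2m-1$. For $i\in\{0,2,\dots,2m-2\}$ let $J_i=[i/\lambda,(i+1)/\lambda]$. These are disjoint subintervals of $[0,1]$. The affine map
$$H_i(z^s,z^u)=\bigl((z^s+i)/\lambda,\ \lambda z^u-i\bigr)$$
takes the strip $B_i=[0,1]\times J_i$ onto $J_i\times[0,1]$.

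Join the identity to $H_i$ in two stages, using the same time parameter for all $i$. First interpolate linearly in the coordinate $z^s$. The image of $B_i$ stays in $B_i$ and ends as $J_i\times J_i$. Then interpolate linearly in the coordinate $z^u$. Now the image stays in $J_i\times[0,1]$. Reparametrize time so that the motion is smooth and is stationary near $r=0$ and $r=1$. At each time the maps are affine with positive diagonal linear parts, and the images of the strips are pairwise disjoint. By compactness the same is true of slightly larger rectangles. The isotopy extension theorem gives a compactly supported $C^\infty$ isotopy $(k_r)_{0\le r\le1}$ of $\R^2$, starting at the identity and stationary near both ends, which agrees with these affine maps near the strips.

Put $H=k_1$ and extend the isotopy smoothly to $r\in\R$ by $k_{r+1}=k_r\circ H$. The set $\Lambda=\bigcap_{n\in\Z}H^n(\bigcup_iB_i)$ is an affine horseshoe, and itineraries conjugate $H|_\Lambda$ to the full shift on $m$ symbols. This gives (a) and (b).

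We have $k_r=k_{r-\lfloor r\rfloor}\circ H^{\lfloor r\rfloor}$. Hence there is $\rho>0$ such that each $k_r$, $|r|\le6$, is affine with diagonal linear part on every ball of radius $2\rho$ centered in $\Lambda$. The diagonal entries are bounded away from $0$ and $\infty$, and for $r=1$ they are $\lambda^{-1}$ and $\lambda$. Taking for $V$ the $\rho$-neighborhood of $\Lambda$, we get (c) and (d). Condition (e) follows from smoothness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
By Lemma~\ref{lem:baker}, we may regard $Z$ as a closed invariant subset of $\Lambda$ in a smooth model with $j=1$. Apply Theorem~\ref{thm:insert} and Lemma~\ref{lem:bounded}.
\end{proof}

A general system is placed in the coordinate $z^c$. The extension of $\varphi$ used below is Klee's trick \cite{Kl}.

\begin{lem}\label{lem:klee}
Let $\varphi$ be an expansive homeomorphism of a compact metric space $Z$ of dimension $d<\infty$. There is a model with $j=4d+3$ such that $H|_\Lambda$ is conjugate to $\varphi$.
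\end{lem}

\begin{proof}
By the Menger--N\"obeling theorem we may assume that $Z\subset\R^q$, where $q=2d+1$. Extend $\varphi$ and $\varphi^{-1}$ to continuous maps $\Phi,\Psi\colon\R^q\to\R^q$. Let $\kappa$ be the homeomorphism of $\R^q\times\R^q=\R^{j-1}$ obtained by applying, in this order,
$$(x,y)\mapsto(x,y+\Phi(x)),\qquad(x,y)\mapsto(x-\Psi(y),y),\qquad(x,y)\mapsto(y,-x).$$
Then $\kappa(x,0)=(\varphi(x),0)$ for $x\in Z$. The first two maps are isotopic to the identity by scaling $\Phi$ and $\Psi$, and the third through rotations. So there is an isotopy $(\kappa_r)_{r\in\R}$ with $\kappa_0$ the identity and $\kappa_{r+1}=\kappa_r\circ\kappa$. Put
$$k_r(z^c,z^s,z^u)=(\kappa_rz^c,\,2^{-r}z^s,\,2^rz^u),\qquad\Lambda=(Z\times\{0\})\times\{0\}\times\{0\}.$$
Conditions (a)--(e) hold with $\lambda=2$, $\rho=1$, any bounded open neighborhood $V$ of $\Lambda$, and $C$ large enough.
\end{proof}

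\begin{proof}[Proof of Theorem~\ref{thm:general}]
By \cite{M3}, a compact metric space with an expansive homeomorphism has finite dimension. Take the model from Lemma~\ref{lem:klee} and apply Theorem~\ref{thm:insert} and Lemma~\ref{lem:bounded} to the whole set $\Lambda$.
\end{proof}

\section{Consequences in dimension three}\label{sec:cons}

Put $h_0=\htop(g)$. Invariant probability measures and periodic points are carried by the chain recurrent set. So for $f$ as in Theorem~\ref{thm:three},
\begin{equation}\label{eq:invariants}
\htop(f)=\max\{h_0,\htop(\varphi)\},\qquad\#\Fix(f^n)=\#\Fix(g^n)+\#\Fix(\varphi^n).
\end{equation}
Recall that the \emph{zeta function} of $f$ is $\zeta_f(s)=\exp\sum_{n\ge1}\#\Fix(f^n)s^n/n$. We use the two-sided $\beta$-shifts $X_\beta$, $\beta>1$ (see \cite{Pa}). They increase with $\beta$, and both the entropy of $X_\beta$ and the exponential growth rate of its periodic points equal $\log\beta$.

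\begin{cor}\label{cor:examples}
Each of the following holds for some expansive $C^\infty$ diffeomorphism $f$ of $\T^3\#\T^3$.
\begin{enumerate}
\item Neither $f$ nor $f|_{\CR(f)}$ is a factor of a shift of finite type.
\item $f$ has infinitely many chain classes.
\item $\zeta_f$ is not rational.
\item The set of measures of maximal entropy of $f$ is affinely homeomorphic to a prescribed nonempty metrizable Choquet simplex.
\end{enumerate}
\end{cor}

\begin{proof}
In each case we apply Theorem~\ref{thm:three} to a suitable subshift $Z$.

(1) Let $Z$ be infinite and minimal, for example Sturmian. Then all periodic points of $f$ lie in $\Omega_0$. If $f$ or $f|_{\CR(f)}$ were a factor of a shift of finite type, the preimage of $\hZ$ would contain a recurrent point. In a shift of finite type such a point is a limit of periodic points. Hence a point of $\hZ$ would be a limit of periodic points of $f$, which is impossible.

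(2) Let $Z$ be the closure of the union of the periodic orbits of $(10^n)^\infty$, $n\ge1$. The word $10^n1$ occurs only in the $n$-th orbit. Thus each of these orbits is open and closed in $Z$, and is a chain class.

(3) Let $Z=X_\beta$ with $\beta>e^{h_0}$ transcendental. By \eqref{eq:invariants}, the series $\zeta_f'/\zeta_f$ has integer coefficients and radius of convergence $1/\beta$. If $\zeta_f$ were rational, this radius would be algebraic.

(4) By \cite{DS}, every nonnegative affine upper semicontinuous function on a metrizable Choquet simplex is, up to affine homeomorphism, the entropy function of a minimal subshift. Apply this to a constant function greater than $h_0$. The measures of maximal entropy of $f$ are then exactly the invariant measures on $\hZ$.
\end{proof}

\begin{cor}\label{cor:family}
For every $h_1>h_0$ there is a $C^\infty$ family $(f_h)_{h\in[h_0,h_1]}$ of expansive diffeomorphisms of $\T^3\#\T^3$ with $\htop(f_h)=h$.
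\end{cor}

\begin{proof}
Use the model of Lemma~\ref{lem:baker} with $m>e^{h_1}$, and regard the shifts $X_\beta$, $\beta\le m$, as subsets of $\Lambda$. Put $Z_h=\bigcap_{e^h<\beta\le m}X_\beta$. By monotonicity, $Z_h$ has entropy $h$ and the set $\{(h,z):h\in[h_0,h_1],\ z\in Z_h\}$ is compact. Choose a $C^\infty$ function $b\colon\R\times\R^2\to[0,1]$, compactly supported in $\R\times V_0$, which equals $1$ exactly on this set. Let $f_h$ be the map built in Section~\ref{sec:insert} from $b(h,\cdot)$. It depends smoothly on $h$, is expansive by Theorem~\ref{thm:insert}, and has entropy $h$ by \eqref{eq:invariants}.
\end{proof}

All our examples have wandering points. For the smooth three-dimensional ones this cannot be avoided, by \cite{Vi}. We have not tried to optimize the dimension $12\dim Z+9$ of the manifold in Theorem~\ref{thm:general}, and we end with the corresponding question.

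\begin{que}
For $d\ge1$, what is the least $n$ such that every chain transitive expansive system of dimension $d$ is a chain class of an expansive homeomorphism of a closed $n$-manifold?
\end{que}

\end{document}
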